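\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf 1}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Crystalline cohomology and no canonical reduction]{Calabi--Yau manifolds with crystalline cohomology\\ and no canonical reduction}
\author{Claude}
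\date{Autonomous unpublished manuscript}

\begin{abstract}
A complex degeneration of Calabi--Yau manifolds with finite monodromy can be filled, after a base change, by a variety with canonical singularities. We show that this weak form of the N\'eron--Ogg--Shafarevich criterion fails in mixed characteristic at every prime $p$. Our examples are defined over $\QQ$. They exist in all dimensions $n\geq3$ if $p\leq19$, and in all dimensions $n\geq 2\log_2p+2$ in general. Their \'etale cohomology is potentially unramified for $\ell\neq p$ and potentially crystalline for $\ell=p$, but every reduced component of the special fiber of every model has Kodaira dimension $-\infty$. We also prove that in a bounded family this can happen for only finitely many $p$.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{Calabi--Yau manifold} of dimension $n$ we mean a smooth, projective, geometrically connected variety $X$ with $\omega_X\simeq\OO_X$ and $H^i(X,\OO_X)=0$ for $0<i<n$. For $X$ over a $p$-adic field, one would like to read the singularities of its best integral model from the Galois action on \'etale cohomology.

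For elliptic curves this is the content of the N\'eron--Ogg--Shafarevich criterion: unramified cohomology implies good reduction \cite{ST}. For K3 surfaces with suitable semi-stable models it implies potentially good reduction \cite{LM,CLL}. Chmiel and Oczko \cite{CO} proved that the criterion breaks down in dimension three. Starting from a complex degeneration of Cynk and van Straten \cite{CvS}, they found for each $p>5$ a Calabi--Yau threefold over $\QQ_p(\sqrt p)$ whose third cohomology is unramified, resp.\ crystalline, and which has no smooth model over any finite extension. Lunardon and Nicaise \cite{LN} showed that the obstruction in the complex example is a birational invariant.

These degenerations are nevertheless mild: the semi-stable model of \cite{CO} has a Calabi--Yau threefold as a component of its special fiber. Over $\mathbb C$ such a component is unavoidable. By theorems of Wang \cite{Wang} and Tosatti \cite{Tosatti}, a projective family of Calabi--Yau manifolds over the punctured disc with finite monodromy acquires, after a finite base change, a central fiber with trivial canonical class and \emph{canonical singularities}. Thus the statement to expect in higher dimensions is that unramified cohomology gives a model with canonical special fiber. We show that even this is false.

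\begin{theorem*}
Let $p$ be a prime and $n\geq 3$. Assume that $p\leq 19$ or $n\geq 2\log_2p+2$. There exist a Calabi--Yau manifold $X$ of dimension $n$ over $\QQ$ and a finite extension $K/\QQ_p$ such that:
\begin{itemize}
\item for every $i$, the representation of $G_K$ on $H^i_{\acute et}(X_{\overline K},\QQ_\ell)$ is unramified for all $\ell\neq p$ and crystalline for $\ell=p$;
\item if $L/K$ is finite and $\mc Y$ is a flat $\OO_L$-scheme of finite type whose generic fiber is a variety birational to $X_L$, then every generically reduced component of the special fiber of $\mc Y$ has Kodaira dimension $-\infty$;
\item for no finite $L/K$ does $X_L$ have a proper flat model over $\OO_L$ whose special fiber is normal with canonical, or even klt, singularities.
\end{itemize}
\end{theorem*}

The Kodaira dimension is taken in the birational sense of Definition \ref{def:kod}. In dimension three the theorem covers the primes $2,3,5$, which are excluded in \cite{CO}, and gives a much stronger form of bad reduction for $7\leq p\leq19$. Unlike \cite{CO}, we do not determine the field $K$, and we obtain no threefolds for $p>19$. The next result explains why some relation between $p$ and $n$ should be expected.

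\begin{theorem}\label{th:large}
Let $\mc X\to T$ be a smooth projective family of Calabi--Yau manifolds of dimension $n$, with $T$ of finite type over $\QQ$. There is a number $p_0$ with the following property. Let $p>p_0$, let $K/\QQ_p$ be finite and let $t\in T(K)$. If inertia acts on $H^n_{\acute et}(X_{t,\overline K},\QQ_\ell)$ through a finite quotient for some $\ell\neq p$, then over a finite extension of $K$ the fiber $X_t$ has a flat projective model whose special fiber is normal, with canonical singularities and trivial canonical class.
\end{theorem}

Consequently, the conclusion of the Main Theorem for $n=3$ and infinitely many $p$ would imply that Calabi--Yau threefolds do not form a bounded family. The theorem also shows that our examples cannot be produced, for all large $p$, by substituting $p$ for the parameter of a complex family.

The examples come from wild ramification. Birationally, the basic ones are quotients $(S\times C)/\mu_p$, where $S$ has trivial canonical class and $C\to\PP^1$ is a cyclic cover of degree $p$. Such quotients go back to Borcea \cite{Borcea}, Voisin \cite{Voisin} and Hunt--Schimmrigk \cite{HS}. We place the branch points of $C$ in two $p$-adic clusters. This forces the quotient to degenerate, just as it would over the complex disc. But the clusters are so close to each other that the Jacobian of $C$ keeps potentially good reduction, as in Raynaud's theorem on $p$-group covers \cite{Raynaud}. For $n=3$ the surface $S$ must keep its $\mu_p$-action and have mild singularities modulo $p$. The bound $19$ is the natural one here, since by Matsumoto \cite{Matsumoto} K3 surfaces with rational double points and a $\mu_p$-action exist in characteristic $p$ exactly for $p\leq19$.

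Section \ref{sec:construction} constructs the manifolds by toric methods. Section \ref{sec:crystalline} treats their cohomology, and Section \ref{sec:no-model} proves the other two parts of the Main Theorem. Theorem \ref{th:large} is proved in Section \ref{sec:large}.

\section{Construction}\label{sec:construction}

We begin with the combinatorial input. Let $\varepsilon_0,\dots,\varepsilon_n$ be the standard basis of $\ZZ^{n+1}$ and let $\one=(1,\dots,1)$.

\begin{definition}
A \emph{toric datum} of dimension $n$ consists of:
\begin{itemize}
\item positive rational \emph{weights} $a_0,\dots,a_n$ with sum $1$, which define the \emph{height} $h(u)=\sum a_iu_i$;
\item a sublattice $\Lambda\subset\ZZ^{n+1}$ of finite index with $\one\in\Lambda$ and $h(\Lambda)=\ZZ$;
\item a smooth projective fan in $N:=\Lambda/\ZZ\one$ whose primitive ray generators are the images of a subset $R$ of
\[
\nabla:=\{u\in\Lambda:\ h(u)=1,\ u_i\geq0\text{ for all }i\}.
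\]
\end{itemize}
\end{definition}

Let $V$ be the toric scheme of the fan over $\ZZ$, with Cox coordinates $z_u$, $u\in R$. Since the fan is smooth, $R\cup\{\one\}$ generates $\Lambda$. The monomials
\[
M_i:=\prod_{u\in R}z_u^{u_i},\qquad i=0,\dots,n,
\]
are anticanonical sections of $V$. They correspond to the affinely independent characters $m_i\in N^\vee$ given by $m_i(u)=u_i-h(u)$.

For $u\in\Lambda$ and a scalar $t\neq 0$, translation by $u\otimes t$ multiplies $M_i$ by $t^{u_i}$, up to a factor independent of $i$. We refer to this as \emph{rescaling}. As $\Lambda$ has finite index, any hypersurface $\sum\beta_iM_i=0$ with all $\beta_i\neq0$ can be rescaled, over a finite extension of the ground field, to
\[
S:=\{M_0+\dots+M_n=0\}\subset V .
\]

\begin{definition}\label{def:adm}
A toric datum is \emph{$p$-admissible} if there are integers $1\leq b<p$ and $j\in\{0,1\}$ such that:
\begin{enumerate}
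\item[(A1)] $e:=b\varepsilon_0+\varepsilon_j$ lies in $\nabla$, and $p\varepsilon_0\in\Lambda$;
\item[(A2)] the image of $\Lambda$ in $\FF_p^{n+1}$ is a hyperplane $\sum\alpha_iu_i=0$, and at least four $\alpha_i$ are non-zero;
\item[(A3)] at any common zero of $M_0,\dots,M_n$, over any field, the non-zero differentials among the $dM_i$ are linearly independent; moreover, there are at least two of them, or there is one with $i\notin\{0,j\}$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:three}
For every prime $5\leq p\leq19$ there is a $p$-admissible datum of dimension $3$.
\end{proposition}

\begin{proof}
Take $w$, $b$, $j$ from the table below, and put $a_i=w_i/p$ and $\Lambda=\{u:\ p\mid\sum w_iu_i\}$. Then (A1) holds because $bw_0+w_j=p$, and (A2) holds with $\alpha=w$. The last three columns are explained below.
\[
\begin{array}{c|c|c|c||c|c|c}
p&w&b&j&\text{remaining weights}&\text{expressions for }p&\text{bound}\\ \hline
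5&(1,1,1,2)&4&0&1,1,2&4\cdot1+1,\ \ 4\cdot1+1,\ \ 2\cdot2+1&8\\
7&(1,1,2,3)&6&0&1,2,3&4\cdot1+3,\ \ 2\cdot2+3,\ \ 2\cdot3+1&8\\
11&(2,5,1,3)&3&1&1,3,5&6\cdot1+5,\ \ 2\cdot3+5,\ \ 2\cdot5+1&13\\
&&&&1,2,3&8\cdot1+3,\ \ 4\cdot2+3,\ \ 3\cdot3+2&19\\
13&(1,3,4,5)&12&0&3,4,5&3\cdot3+4,\ \ 2\cdot4+5,\ \ 2\cdot5+3&15\\
17&(2,7,3,5)&5&1&3,5,7&4\cdot3+5,\ \ 2\cdot5+7,\ \ 2\cdot7+3&21\\
&&&&2,3,5&6\cdot2+5,\ \ 4\cdot3+5,\ \ 3\cdot5+2&29\\
19&(3,7,4,5)&4&1&4,5,7&3\cdot4+7,\ \ 3\cdot5+4,\ \ 2\cdot7+5&25\\
&&&&3,4,5&5\cdot3+4,\ \ 4\cdot4+3,\ \ 3\cdot5+4&34
\end{array}
\]
These six vectors $w$ are among the $95$ weight systems of K3 hypersurfaces, so the convex hull of $\nabla$ is a reflexive polytope with interior point $\one$ \cite[Section 3 and Table II]{Skarke}. A three-dimensional reflexive polytope has a smooth projective fan given by a lattice triangulation of its boundary \cite[Section 2.2]{Batyrev}. We choose such a fan.

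We claim that if $y\in\ZZ^4_{\geq0}$ has height $2$, and $y_i>0$ for all $i$ other than one index $i_0\in\{0,j\}$, then $y$ is a sum of two elements of $\nabla$. If also $y_{i_0}>0$, write $y=\one+(y-\one)$. Suppose $y_{i_0}=0$. For each of the three remaining indices $i$, the table gives an expression $p=t_i\cdot w_i+w_{i'}$ with $i'\neq i,i_0$. If $y_i\geq t_i$, we can split $t_i\varepsilon_i+\varepsilon_{i'}\in\nabla$ off from $y$. If this fails for all three indices, then $2p\leq\sum(t_i-1)w_i$. This sum is shown in the last column and is less than $2p$. The claim follows.

Now take a common zero of the $M_i$, and let $u^1,\dots,u^c\in R$ generate the cone of its torus orbit, $1\leq c\leq3$. The vector $y=u^1+\dots+u^c-\one$ is non-negative of height $c-1$. The points $u^1,\dots,u^c$ lie on one facet, so there is a linear form $\varphi$ on $N$ with $\varphi\leq1$ on $\nabla$ and $\varphi(y)=c$. Hence $y$ is not a sum of $c-1$ elements of $\nabla$. This forces $c=3$. The $M_i$ are then pairwise distinct monomials in the three local coordinates, of degrees $y_i+1$. So $dM_i\neq0$ exactly when $y_i=0$, and these differentials are independent. The rest of (A3) is the claim.
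\end{proof}

For the other primes we build the fan in steps. A \emph{block} of level $d$ and rank $r$ consists of positive rational weights $a_1,\dots,a_r$ with sum $1/d$, a sublattice $\Lambda\subset\ZZ^r$ of finite index with $\one\in\Lambda$ and $h(\Lambda)=\frac1d\ZZ$, and a projective $\Lambda$-unimodular subdivision of $\RR^r_{\geq0}$ all of whose primitive generators have height $1/d$ or $1$. The \emph{trivial} block of level $d$ has $r=1$ and $\Lambda=\ZZ$. Part (ii) of the next lemma rests on the identity $\frac1d=\frac1{d+1}+\frac1{d(d+1)}$. This identity generates Sylvester's sequence, for which unimodular triangulations were constructed by Singh \cite{Singh}.

\begin{lemma}\label{lem:blocks}
Suppose we are given either
\begin{enumerate}
\item[(i)] $q$ blocks of level $qd$, or
\item[(ii)] one block of level $q$ and one of level $qd$, where $q=d+1\geq 3$.
\end{enumerate}
Let $\Lambda'$ be the product of their lattices. Then $\Lambda=\{u\in\Lambda':h(u)\in\frac1d\ZZ\}$ has index $q$ in $\Lambda'$ and is the lattice of a block of level $d$.
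\end{lemma}

\begin{proof}
The weights add up to $1/d$, and $\Lambda$ is the kernel of the surjection $\chi=qd\,h\colon\Lambda'\to\ZZ/q$. Start with the product subdivision. Its generators outside $\Lambda$ have height $1/(qd)$, where $\chi=1$, or in case (ii) also height $1/q$, where $\chi=-1$.

In case (ii), whenever generators $g,g'$ of heights $1/q$ and $1/(qd)$ span a cone, perform the star subdivision at $g+g'$. The new generator has height $1/d$, so this removes one such pair and creates none. We may therefore assume that, within each cone, all generators outside $\Lambda$ have the same height.

Let $g_1,\dots,g_s$ be all the generators outside $\Lambda$. Fix a projective unimodular triangulation of the dilated simplex $\{y\in\RR^s_{\geq0}:\sum y_i=q\}$, as in \cite[Chapter III]{KKMS}. Consider a cone with generators $g_i$, $i\in I$, and $f_1,\dots,f_t\in\Lambda$. An integral combination $\sum y_ig_i+\sum x_lf_l$ lies in $\Lambda$ if and only if $q\mid\sum y_i$. Subdivide the cone into the cones spanned by $f_1,\dots,f_t$ and by the simplices in the face $I$ of the triangulation. These cones are $\Lambda$-unimodular, and the subdivisions agree on common faces. A convex function defining the triangulation shows that the result is projective. Each new generator is a sum of $q$ vectors of the same height $1/(qd)$ or $1/q$, so it has height $1/d$ or $1$.
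\end{proof}

\begin{proposition}\label{prop:all}
A $p$-admissible datum of dimension $n$ exists if $p=2$ and $n\geq3$, if $p=n=3$, and if $p$ is odd and $n\geq2\log_2p+2$.
\end{proposition}

\begin{proof}
A block of level $1$ and rank $n+1$ gives a toric datum, by projecting to $N$ the cones in the boundary of the orthant. Indeed, the generators of a maximal such cone form a basis of some $\Lambda\cap\{u_i=0\}$, so together with $\one$ they form a basis of $\Lambda$. The resulting smooth fan is a projective subdivision of the fan of a simplex, hence is projective. Each cone lies in some $\{u_i=0\}$, so the $M_i$ have no common zero and (A3) is vacuous.

In each case below one of the ingredients is a trivial block of level $p$, which we give the index $0$. The vector $p\varepsilon_0$ has height $1$, so it survives every application of Lemma \ref{lem:blocks}. Thus (A1) holds with $b=p-1$ and $j=0$, and only (A2) has to be checked.

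For $p=2$, combine $n$ trivial blocks of level $2n$, and then add a trivial block of level $2$. We get $\Lambda=\{u:\ 2n\mid nu_0+u_1+\dots+u_n\}$. So $\alpha=(n,1,\dots,1)$ modulo $2$, which has at least four non-zero entries when $n\geq3$.

For $p=n=3$, combine two trivial blocks of level $6$, and then add two trivial blocks of level $3$. The weights are $(\frac13,\frac13,\frac16,\frac16)$ and the index is $6$, so $\alpha_i=3a_i\neq0$ for all $i$.

Let $p$ be odd and $n\geq2\log_2p+2$. Pass from $p-1$ to $1$ by halving even numbers and subtracting $1$ from odd ones. As $p-1$ is even, this takes $t\leq2\lfloor\log_2(p-1)\rfloor-1$ steps. Put $r=n-t\geq3$. Applying (i) with $q=2$ repeatedly to trivial blocks, we get a block of level $p(p-1)$, rank $r$ and index $2^{r-1}$, with weights of the form $1/(2^ip(p-1))$. By (ii), adding a trivial block of level $p$ gives a block of level $p-1$. Now follow the $t$ steps. At an even level $d'$ add a trivial block of level $d'$, and at an odd level $d'>1$ add a trivial block of level $d'(d'-1)$. We end with level $1$ and rank $n+1$. The index of $\Lambda$ is divisible by $p$ exactly once. The numbers $pa_i$ are $p$-integral, and $r+1\geq4$ of them are $p$-adic units. So (A2) holds with $\alpha_i=pa_i$ modulo $p$.
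\end{proof}

Fix a $p$-admissible datum. The role of (A2) is to control the singularities of $S$ modulo $p$.

\begin{lemma}\label{lem:hessian}
Over an algebraically closed field of characteristic $p$, the Hessian of a local equation of $S$ has rank at least $2$ at every singular point. In particular, $S$ is reduced.
\end{lemma}

\begin{proof}
We may work in Cox coordinates, since this only multiplies $S$ locally by a torus. Put $\Phi=\sum M_i$ and $D_u=z_u\,\partial/\partial z_u$, so that $D_uM_i=u_iM_i$. At a singular point the vector $(M_i)$ is non-zero by (A3), and it is orthogonal to $R\cup\{\one\}$. Hence $(M_i)=t\alpha$ with $t\neq0$, and
\[
z_uz_{u'}\frac{\partial^2\Phi}{\partial z_u\partial z_{u'}}=D_uD_{u'}\Phi=t\sum_i\alpha_iu_iu_i'\qquad(u,u'\in R).
\]
The form $\sum\alpha_iu_iu_i'$ has rank at least $4$ on $\FF_p^{n+1}$, hence rank at least $2$ on the hyperplane $\sum\alpha_iu_i=0$. This hyperplane is spanned by $R$ and $\one$, and $\one$ lies in the radical of the restricted form. This proves the first assertion. The second follows because the Hessian has rank at most $1$ at a general point of a multiple component.
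\end{proof}

We now let the coefficients of $S$ vary over $\PP^1$. Let $\nu\in N$ be the image of $e$, so that $m_i(\nu)=e_i-1$. For $r=1,2$ put
\[
P_r:=\big((\Aff^2\setminus0)\times V\big)/\Gm,\qquad t\cdot(s_0,s_1,x)=(ts_0,\,ts_1,\,\nu(t)^{-r}x).
\]
This is a smooth projective toric variety and a $V$-bundle over $\PP^1$. Let $\Gamma$ be the class of a fiber. If $g_i$ are binary forms of degrees $re_i$, then $\sum g_ix^{m_i}$ has weight $r$ for this action, while $(s_0ds_1-s_1ds_0)\wedge d\log x_1\wedge\dots\wedge d\log x_n$ has weight $2$. So $\sum g_iM_i=0$ defines a divisor on $P_r$, and
\begin{equation}\label{eq:class}
\Big\{\sum g_iM_i=0\Big\}\sim-K_{P_r}-(2-r)\Gamma .
\end{equation}

Put $\gamma=s_0s_1$ and $\delta=(s_1^b-ps_0^b)(s_0^b-ps_1^b)$. If $j=0$ set $c_0=\gamma\delta$, and if $j=1$ set $c_0=\delta$ and $c_1=\gamma$. Set all other $c_i$ equal to $1$. The $c_i$ are square-free and pairwise coprime over $\QQ$, and $\deg c_i=2e_i$. We define
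\begin{equation}\label{eq:X}
X:=\Big\{\sum_{i=0}^nc_iM_i=0\Big\}\subset P_{2,\QQ},
\end{equation}
and we write $s=s_1/s_0$.

\begin{theorem}\label{th:con}
The variety $X$ is a Calabi--Yau manifold of dimension $n$. It has an involution $\iota$ whose fixed locus is the union of the fibers over $s=\pm1$.
\end{theorem}

\begin{proof}
At a singular point the vector $(c_iM_i)$ is orthogonal to $R\cup\{\one\}$, so it vanishes, the characteristic being $0$. At most one $c_i$ vanishes at this point, and then $i\in\{0,j\}$. If some $M_i\neq0$, then $c_i=0$ and all other monomials vanish. The derivative of the equation along $\PP^1$ is then $M_i\,dc_i\neq0$. If all $M_i$ vanish, the differential of the equation is $\sum c_i\,dM_i$, which is non-zero by (A3). So $X$ is smooth.

By \eqref{eq:class}, $X$ is anticanonical. The sequence $0\to\omega_{P_2}\to\OO_{P_2}\to\OO_X\to0$ gives $h^0(\OO_X)=1$ and $h^i(\OO_X)=0$ for $0<i<n$.

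The involution exchanges $s_0$ and $s_1$, which preserves $\gamma$ and $\delta$. It acts trivially on the fibers over $s=\pm1$ because $\nu(-1)^{-2}=1$.
\end{proof}

To reach all dimensions when $3\leq p\leq19$, we use the construction of Cynk and Hulek \cite{CH}. Let $E$ be the elliptic curve $y^2=x^3-x$, which has good reduction at odd primes. Let $X_n$ be a Calabi--Yau manifold of dimension $n$ with an involution $\iota$ whose fixed locus is a non-empty smooth divisor $D_n$. Put
\begin{equation}\label{eq:CH}
X_{n+1}:=\operatorname{Bl}_{D_n\times E[2]}(X_n\times E)\big/(\iota,-1).
\end{equation}
This is a crepant resolution of transversal $A_1$ singularities. Since $\iota$ acts by $-1$ on the volume form and on $H^n(\OO_{X_n})$, the K\"unneth formula shows that $X_{n+1}$ is a Calabi--Yau manifold. The involution induced by $(\iota,1)$ has fixed locus
\[
D_{n+1}=(D_n\times\PP^1)\sqcup\big((X_n/\iota)\times E[2]\big),
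\]
so the construction can be repeated.

By \emph{our examples} we mean the manifolds \eqref{eq:X} and, for odd $p$, those obtained from them by iterating \eqref{eq:CH}. By Propositions \ref{prop:three} and \ref{prop:all}, there is one for every pair $(p,n)$ in the Main Theorem.

\section{Crystalline cohomology}\label{sec:crystalline}

We will cut our examples into pieces whose cohomology comes from abelian varieties with potentially good reduction. The essential piece is the smooth projective curve
\[
C:\quad y^p=f(s),\qquad f(s):=\delta/\gamma^b=1+p^2-p(s^b+s^{-b}).
\]
The following computation is modelled on the stable reduction of Fermat curves \cite{CM}.

\begin{lemma}\label{lem:curve}
The Jacobian of $C$ has potentially good reduction at $p$.
\end{lemma}

\begin{proof}
If $p=2$, then $b=1$ and $C$ is branched at $0,\frac12,2,\infty$. Its $j$-invariant $2^4\cdot13^3/3^2$ is $2$-integral.

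Let $p$ be odd. The cover is totally ramified at $2b+2$ points, so $C$ has genus $b(p-1)$. We work over a sufficiently large finite extension of $\QQ_p$, over which $C$ has a regular semi-stable model. Choose $\lambda,\rho$ with $\lambda^{p-1}=-p$ and $\rho^2=\lambda$. For each $\zeta$ with $\zeta^{2b}=1$ substitute
\[
s=\zeta(1+\rho x),\qquad y=f(\zeta)^{1/p}(1+\lambda z).
\]
We have $s^b+s^{-b}=\zeta^b(2+b^2\lambda x^2+O(\rho^3))$ and $(1+\lambda z)^p=1-p\lambda(z^p-z+O(\lambda))$. The equation of $C$ therefore reduces to
\[
z^p-z=\zeta^bb^2x^2,
\]
a curve of genus $(p-1)/2$. This gives $2b$ valuations of the function field of $C$ whose residue fields have that genus. They are distinct because the $\zeta$ remain distinct modulo $p$. A valuation of this kind centered at a closed point of a regular model would have residue genus $0$ (Lemma \ref{lem:ab} below). So all of them are components of the semi-stable fiber. Their genera add up to the genus of $C$. Hence the dual graph is a tree, and the Jacobian has good reduction.
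\end{proof}

\begin{definition}
A variety $Z$ over $\overline\QQ$, possibly reducible, is \emph{$p$-good} if there are a number field $F$, a model of $Z$ over $F$, and an abelian variety $A/F$ with good reduction at all places above $p$, with the following property: for every prime $\ell$, each Jordan--H\"older factor of the $G_F$-module $H_c^*(Z,\QQ_\ell)$ occurs in $H^*(A_{\overline\QQ},\QQ_\ell)$.
\end{definition}

We are free to enlarge $F$, and to replace $A$ by its product with another such abelian variety. If $Z'\subset Z$ is closed and two of $Z$, $Z'$, $Z\setminus Z'$ are $p$-good, then so is the third. The class is also closed under products, quotients by finite groups, and projectivizations of vector bundles. Hence it is closed under blowing up a smooth $p$-good center in a smooth variety. It contains tori, and all smooth curves whose Jacobians have potentially good reduction above $p$.

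\begin{lemma}\label{lem:delsarte}
For any $\beta_i\in\overline\QQ$, the subvariety $\{\sum\beta_iM_i=0\}\subset V$ is $p$-good.
\end{lemma}

\begin{proof}
Jacobians of Fermat curves have complex multiplication, hence potentially good reduction \cite{ST}. By Shioda and Katsura \cite{SK}, a Fermat hypersurface arises from a product of two Fermat hypersurfaces of lower dimension by a blow-up, a finite quotient and a blow-down, whose centers are unions or products of lower-dimensional Fermat hypersurfaces. So Fermat hypersurfaces are $p$-good. By induction on the dimension, so are their open parts on which no coordinate vanishes.

On a torus orbit $O\subset V$, each term $\beta_iM_i$ vanishes either identically or nowhere. If at most one term survives, our variety meets $O$ in $O$ or in $\varnothing$. Otherwise its equation is $1+\sum\beta_i'\chi_i=0$, with linearly independent characters $\chi_i$ of $O$. The preimage of this locus under a suitable isogeny is the product of a torus and the open part of a Fermat hypersurface. Thus all the strata are $p$-good.
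\end{proof}

\begin{proposition}\label{prop:good}
Our examples are $p$-good.
\end{proposition}

\begin{proof}
Let $X$ be as in \eqref{eq:X}. Put $U=\PP^1\setminus\{\gamma\delta=0\}$, and let $C^\circ\to U$ be the \'etale $\mu_p$-cover induced by $C$. On $C^\circ$, in the chart $s_0=1$, we have $c_0=s^{e_0}y^p$ and $c_i=s^{e_i}$ for $i>0$. By (A1), both $e$ and $p\varepsilon_0$ lie in $\Lambda$. Rescaling therefore gives $X\times_{\PP^1}C^\circ\simeq S\times C^\circ$, and so
\[
X|_U\simeq(S\times C^\circ)/\mu_p .
\]
This is $p$-good by Lemmas \ref{lem:curve} and \ref{lem:delsarte}. Every closed fiber of $X\to\PP^1$ is $p$-good by Lemma \ref{lem:delsarte}. So $X$ and the fixed locus of $\iota$ are $p$-good. Finally, if $X_n$ and $D_n$ are $p$-good and $p$ is odd, then so are $X_{n+1}$ and $D_{n+1}$.
\end{proof}

This yields the first part of the Main Theorem.

\begin{theorem}\label{th:cryst}
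For each of our examples $X$ there is a finite extension $K/\QQ_p$ such that every $H^i_{\acute et}(X_{\overline K},\QQ_\ell)$ is unramified for $\ell\neq p$ and crystalline for $\ell=p$.
\end{theorem}

\begin{proof}
Take $F$ and $A$ as in the definition, with $X_F$ as the model, and let $K$ be a completion of $F$ above $p$. Put $H=H^i_{\acute et}(X_{\overline K},\QQ_\ell)$. Comparing weights at a place where both $X$ and $A$ have good reduction, we see that the Jordan--H\"older factors of the $G_F$-module $H$ occur in $H^i(A_{\overline\QQ},\QQ_\ell)$.

Let $\ell\neq p$. These factors are unramified over $K$. So inertia acts unipotently on $H$, and all Frobenius eigenvalues on $H$ have weight $i$. The monodromy operator lowers weights by $2$, so it vanishes, and $H$ is unramified.

Let $\ell=p$. The representation $H$ is potentially semi-stable \cite{Tsuji}, and its factors are crystalline over $K$. The functor $D_{pst}$ is exact, so inertia acts on $D_{pst}(H)$ unipotently and through a finite quotient, hence trivially. Thus $H$ is semi-stable. By \cite{KatzMessing}, all eigenvalues of the linearized Frobenius on $D_{st}(H)$ have weight $i$. Again the monodromy operator vanishes, so $H$ is crystalline.
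\end{proof}

\section{Lack of a canonical model}\label{sec:no-model}

We treat all models at once by working with valuations. No resolution of singularities is needed.

\begin{definition}[cf.\ \cite{Luo}]\label{def:kod}
Let $F$ be a function field in $n$ variables over a finite field. A pluricanonical form $\theta\in(\Omega^n_F)^{\otimes m}$, $m\geq1$, is \emph{regular} if it has no pole along any prime divisor of any normal variety with function field $F$. If there is no non-zero regular pluricanonical form, we write $\kappa(F)=-\infty$ and say that the varieties with function field $F$ have Kodaira dimension $-\infty$.
\end{definition}

For smooth proper varieties this is the usual notion. We will use three immediate consequences of the definition. Namely, $\kappa(F)=-\infty$ in each of the following cases:
\begin{itemize}
\item $F$ is \emph{ruled}, that is, $F=F_0(\tau)$ with $\tau$ transcendental over $F_0$;
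\item $F$ has a normal projective model on which $-K$ is linearly equivalent to a non-zero effective divisor;
\item $\kappa(F')=-\infty$ for some finite \emph{separable} extension $F'/F$, since non-zero regular forms pull back to non-zero regular forms.
\end{itemize}

\begin{definition}
Let $X$ be a geometrically integral variety over a finite extension $L$ of $\QQ_p$. A discrete valuation $v$ of $L(X)$ is \emph{reduced} if it extends the valuation of $L$, has the same value group, and its residue field $k(v)$ has transcendence degree $\dim X$ over $\FF_p$.
\end{definition}

A generically reduced component of the special fiber of a flat model of finite type defines a reduced valuation, whose residue field is the function field of that component. If $L'/L$ is finite, the localizations of $\OO_v\otimes_{\OO_L}\OO_{L'}$ at its maximal ideals define reduced valuations of $L'(X)$, with residue fields finite and separable over $k(v)$. So in proving $\kappa(k(v))=-\infty$ we may enlarge $L$ at will.

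As in \cite{CO}, a basic tool is the following theorem of Abhyankar.

\begin{lemma}[Proposition 3, \cite{Ab}]\label{lem:ab}
Let $B$ be a regular local domain of dimension $d\geq2$ with residue field $k_B$. Let $v$ be a valuation of its fraction field which dominates $B$, such that $k(v)$ has transcendence degree $d-1$ over $k_B$. Then $k(v)=F_0(\tau)$ for some field $F_0\supset k_B$ and some $\tau$ transcendental over $F_0$.
\end{lemma}

We apply it to local rings of smooth schemes over a discrete valuation ring $\OO_w$, at points of the special fiber which are not generic. The hypothesis on $v$ then says that the transcendence degree of $k(v)/k(w)$ equals the relative dimension. We also need a version which allows the singularities of Lemma \ref{lem:hessian}.

\begin{lemma}\label{lem:nodal}
Let $\OO_w$ be a discrete valuation ring with infinite residue field $k(w)$. Let $\mc S\subset\Aff^n_{\OO_w}$ be an integral flat hypersurface with smooth generic fiber and reduced special fiber. Let $v$ be a discrete valuation of its function field which dominates $\OO_w$, such that $k(v)/k(w)$ has transcendence degree $n-1$. Assume that $v$ is centered at a non-generic point $\xi$ of the special fiber, and that at $\xi$ this fiber is smooth or has Hessian of rank at least $2$. Then some finite separable extension of $k(v)$ is ruled.
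\end{lemma}

\begin{proof}
The smooth case is Lemma \ref{lem:ab}, so assume that the fiber is singular at $\xi$. A symmetric bilinear form of rank at least $2$ is non-degenerate on some plane; in characteristic $2$ note that a Hessian is alternating. Since $k(w)$ is infinite, after a linear change of coordinates over $\OO_w$ the Hessian in the first two variables is invertible at $\xi$. Near $\xi$, the projection $\mc S\to\Aff^{n-2}_{\OO_w}$ to the other variables is then a flat family of nodal curves, with a node at $\xi$.

By the local structure of such families \cite[Tag 0CBY]{stacks}, there are pointed \'etale morphisms
\[
(\mc S,\xi)\longleftarrow(\mc S',\xi')\longrightarrow(\mc S'',\xi''),\qquad \mc S''=\Spec A[x,y]/(xy-g),
\]
where $A$ is a domain \'etale over $\Aff^{n-2}_{\OO_w}$, $g\in A$, and $x=y=0$ at $\xi''$. The scheme $\mc S$ is normal by Serre's criterion, so $g\neq0$.

The \'etale $\OO_v$-scheme $\mc S'\times_{\mc S}\Spec\OO_v$ has a point above $\xi'$. Its local ring there defines a valuation $v'$ with $k(v')/k(v)$ finite and separable. Let $v''$ be the restriction of $v'$ to the function field of $\mc S''$. Since $\mc S'\to\mc S''$ is \'etale, $\OO_{v'}$ is also a local ring of $\mc S'\times_{\mc S''}\Spec\OO_{v''}$. Hence $k(v')$ is a compositum of $k(v'')$ and $k(\xi')$ over $k(\xi'')$.

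The morphism $\mc S''\to\Spec A[x]$ is birational and its target is smooth over $\OO_w$. The center of $v''$ on the target lies in $\{x=0\}$ and has residue field $k(\xi'')$. By Lemma \ref{lem:ab}, $k(v'')=F_0(\tau)$ with $F_0\supset k(\xi'')$. Therefore $k(v')=(F_0\cdot k(\xi'))(\tau)$ is ruled.
\end{proof}

\begin{proposition}\label{prop:kod}
Let $X$ be as in \eqref{eq:X} and let $L/\QQ_p$ be finite. Then $\kappa(k(v))=-\infty$ for every reduced valuation $v$ of $L(X)$.
\end{proposition}

\begin{proof}
Let $w$ be the restriction of $v$ to $L(s)$, and let $k$ be the residue field of $L$. The transcendence degree of $k(v)/k(w)$ is at most $n-1$, and that of $k(w)/k$ is at most $1$. So both bounds are attained. Choose a function in $L(s)$ with transcendental residue, and enlarge $L$ so that this function and $\gamma\delta$ split into linear factors. Since $w$ has the same value group as $L$, each linear factor can be scaled to a $w$-unit. One of them, say $\sigma=(s-a)/\rho$, has transcendental residue. Thus $w$ is the Gauss valuation for $\sigma$, and $k(w)=k(\sigma)$.

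\emph{The two clusters.} The form $c_i$ has exactly $e_i$ zeros in each of the sets
\[
B'=\{0\}\cup\{s^b=p\},\qquad B''=\{\infty\}\cup\{s^b=1/p\}.
\]
The reduction map $\PP^1(L)\to\PP^1(k)$ defined by $\sigma$ is constant on one of these sets. Indeed, if the disc $|s-a|\leq|\rho|$ misses one of them, that set reduces to $\infty$. If it meets both, then $|\rho|\geq|p|^{-1/b}$. This exceeds the diameter $|p|^{1/b}$ of $B'$, so $B'$ reduces to one point.

Write $c_i=\beta_i\tilde c_i$, where $\beta_i\in L^\times$ and $\tilde c_i$ is a primitive form over $\OO_L$ in the homogeneous coordinates attached to $\sigma$. By the previous paragraph, the reductions of these forms are
\begin{equation}\label{eq:collapse}
\bar c_i=l^{e_i}g_i,\qquad \deg g_i=e_i,\quad g_i\neq0,
\end{equation}
with a linear form $l$ independent of $i$.

\emph{A model over $\OO_w$.} After enlarging $L$ we can remove the $\beta_i$ by rescaling. Then
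\[
\mc S:=\Big\{\sum\tilde c_i(1,\sigma)M_i=0\Big\}\subset V_{\OO_w}
\]
is a flat projective model of the generic fiber of $X_L\to\PP^1$, which is smooth and integral. Its special fiber becomes isomorphic to $S$ over $\overline{k(\sigma)}$, so Lemma \ref{lem:hessian} applies to it. Let $\xi$ be the center of $v$ on $\mc S$. If $\xi$ is not a generic point of the special fiber, then Lemma \ref{lem:nodal}, applied in a toric chart, gives $\kappa(k(v))=-\infty$.

Suppose that $\xi$ is a generic point. The special fiber is reduced, so $\OO_{\mc S,\xi}=\OO_v$ and $k(v)=k(\xi)$. Since $e\in\Lambda$, the factors $l^{e_i}$ in \eqref{eq:collapse} can be removed by rescaling over $k(\sigma)$. This identifies the special fiber of $\mc S$ with the generic fiber over $\PP^1_k$ of
\[
D:=\Big\{\sum g_iM_i=0\Big\}\subset P_{1,k}.
\]
So $k(v)$ is the function field of a component $Y$ of $D$ which has multiplicity one and dominates $\PP^1_k$. By \eqref{eq:class} and adjunction,
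\[
\omega_Y\simeq\OO_Y\big(-\Gamma-(D-Y)\big).
\]
On the normalization of $Y$, the anticanonical class is thus the sum of the conductor and the pull-backs of $D-Y$ and $\Gamma$. All three are effective, and the last is non-zero. Hence $\kappa(k(v))=-\infty$.
\end{proof}

\begin{lemma}\label{lem:raise}
Let $p$ be odd. If the conclusion of Proposition \ref{prop:kod} holds for $X_n$, then it holds for the manifold $X_{n+1}$ in \eqref{eq:CH}.
\end{lemma}

\begin{proof}
Let $v$ be a reduced valuation of $L(X_{n+1})$, and write $L(X_n\times E)=L(X_{n+1})(\sqrt g)$. After a ramified quadratic extension of $L$ we may take $g$ to be a $v$-unit. As $p$ is odd, $v$ extends to a reduced valuation $v'$ of $L(X_n\times E)$ with $k(v')/k(v)$ separable. The restriction $w$ of $v'$ to $L(X_n)$ is reduced as well, so $\kappa(k(w))=-\infty$.

Consider the center of $v'$ on the smooth model of $E$ over $\OO_w$. If it is a closed point, then $k(v')$ is ruled by Lemma \ref{lem:ab}. Otherwise $k(v')$ is the function field of $Y\times\overline E$, where $Y$ is a model of $k(w)$ and $\overline E$ is the reduction of $E$. A regular $m$-canonical form on it has no poles on the curve $\overline E_{k(w)}$. So it is the product of a form $\theta$ on $Y$ and the $m$-th power of the invariant differential. Since $Y$ can be any normal model, $\theta$ is regular, hence zero. In both cases $\kappa(k(v'))=-\infty$, and therefore $\kappa(k(v))=-\infty$.
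\end{proof}

Proposition \ref{prop:kod} and Lemma \ref{lem:raise} prove the second part of the Main Theorem. The third part follows from it.

\begin{theorem}\label{th:bad}
Let $X$ be one of our examples and let $L/\QQ_p$ be finite. There is no proper flat model $\mc Y$ of $X_L$ over $\OO_L$ whose special fiber $Y_0$ is a normal scheme with klt singularities. This remains true if $\mc Y$ is allowed to be an algebraic space.
\end{theorem}

\begin{proof}
Suppose that $\mc Y$ exists. The fiber $Y_0$ is connected and normal, hence integral. It defines a reduced valuation $v$. In the case of an algebraic space we use here that points of codimension one have scheme neighborhoods \cite[Tag 0ADD]{stacks}.

Scale a volume form of $X_L$ so that it generates $\Omega^n_{\mc Y/\OO_L}$ at the generic point of $Y_0$. It then has no zeros or poles on the smooth locus of $\mc Y$. Its restriction $\bar\omega$ to $Y_0$ therefore has divisor zero, so $K_{Y_0}\sim0$. The order of $\bar\omega$ along a prime divisor over $Y_0$ is the discrepancy of that divisor. It is an integer greater than $-1$. As $Y_0$ is proper, $\bar\omega$ is a non-zero regular form on $k(v)$. This contradicts $\kappa(k(v))=-\infty$.
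\end{proof}

\section{Large primes}\label{sec:large}

We deduce Theorem \ref{th:large} from the complex case by spreading out a suitable compactification. Two results in characteristic zero are used.

The first is the theorem of Koll\'ar and Xu \cite{KX} that the irreducible components of the moduli space of polarized semi-log-canonical Calabi--Yau pairs are projective. We use it in the following form. Let $\mc X\to T$ be as in Theorem \ref{th:large}, with $T$ integral. Then there are a smooth projective $\QQ$-variety $B$, a simple normal crossing divisor $D=\bigcup D_i\subset B$, and a dominant morphism $B\setminus D\to T$, such that the pull-back of $\mc X$ extends to a flat projective family $\mc Y\to B$ with semi-log-canonical fibers, and $K_{\mc Y/B}$ is $\QQ$-Cartier and numerically trivial on the fibers. To obtain this form, choose a smooth ample divisor over an open subset of $T$, pass to a finite cover of the moduli space which carries a family, and resolve the base.

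The second is the result quoted in the introduction.

\begin{lemma}[\cite{Wang}; Theorem 1.2, \cite{Tosatti}]\label{lem:WT}
Consider a flat projective family over the complex disc whose fibers away from $0$ are Calabi--Yau manifolds of dimension $n$, with finite monodromy on $H^n$. After a finite base change, it is isomorphic over the punctured disc to a family with trivial canonical class whose central fiber is normal with canonical singularities.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:large}]
By Noetherian induction we may assume that $T$ is integral and replace it by a dense open subset. Take $\mc Y\to B$ as above, with $B\setminus D\to T$ surjective. Stratify $B$ by the connected components $Z$ of the sets $\bigcap_{i\in I}D_i\setminus\bigcup_{i\notin I}D_i$. Along $Z$ we have commuting local monodromy operators $\gamma_i$, $i\in I$, on $H^n$. Call $Z$ \emph{mild} if all its geometric fibers are normal, with canonical singularities and trivial canonical class.

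We claim that $Z$ is mild if $\prod_{i\in I}\gamma_i^{r_i}$ has finite order for some positive integers $r_i$. Through a given complex point of $Z$ choose an algebraic arc meeting $D_i$ to order $r_i$. The induced family $\mc W$ over the disc has finite monodromy. After a base change, let $\mc W'$ be the family given by Lemma \ref{lem:WT}. By inversion of adjunction, $(\mc W,W_0)$ is log canonical and $(\mc W',W_0')$ is plt. Both log canonical classes are $\QQ$-linearly trivial. So the log discrepancies of a divisor $G$ for the two pairs differ by $c\cdot\operatorname{ord}_G(t)$, where $t$ is the parameter of the disc and $c$ does not depend on $G$. Taking for $G$ a component of $W_0$, and then $W'_0$, gives $c=0$. Hence $(\mc W,W_0)$ has a single log canonical place, and so it is plt with $W_0$ irreducible. Thus $W_0$ is normal and klt \cite[5.50, 5.51]{KM}. As in the proof of Theorem \ref{th:bad} we have $K_{W_0}\sim0$, so $W_0$ is canonical. This proves the claim.

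Spread everything out over $\ZZ[1/p_0!]$, so that $B$ is smooth and projective, $D$ has relative simple normal crossings, and $\mc Y\to B$ is flat, projective, and smooth over $B\setminus D$. After increasing $p_0$, the fibers over mild strata have the same properties in positive characteristic. Indeed, on an integral subvariety of a mild stratum take a resolution of the generic fiber and a volume form which is regular on it. These data spread out over a dense open subset of the closure of the subvariety, and we conclude by Noetherian induction.

Now let $p>p_0$ and let $t$ be as in the theorem. Lift $t$ to a point of $(B\setminus D)(L)$ with $L/K$ finite. It extends to $\Spec\OO_L\to B$. Let $Z$ be the stratum containing the image $z$ of the closed point, and let $r_i>0$, $i\in I$, be the intersection multiplicities with the $D_i$. The $\ell$-adic local system $H^n$ is tame along $D$, since the generic points of $D$ have characteristic $0$. By Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, on the complement of $D$ in the strict henselization of $B$ at $z$ it is a representation of $\prod_{\ell'\neq p}\ZZ_{\ell'}(1)^I$. Specializing from the generic point of $Z$ shows that the generators act by the same operators $\gamma_i$ as in characteristic $0$. The image of the inertia group of $L$ is topologically generated by $\prod\gamma_i^{r_i}$, so this element has finite order. By the claim $Z$ is mild, and $\mc Y\times_B\Spec\OO_L$ is the required model.
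\end{proof}

\end{document}
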